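\documentclass[11pt]{amsart}
\usepackage{amssymb}

\newcommand{\C}{{\mathbb C}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\V}{{\mathbb V}}
\newcommand{\W}{{\mathbb W}}
\newcommand{\Ga}{\Gamma}
\newcommand{\la}{\lambda}
\newcommand{\M}{{\mathcal M}}
\newcommand{\Mtil}{\widetilde{\mathcal M}}
\newcommand{\cA}{{\mathcal A}}
\newcommand{\cB}{{\mathcal B}}
\newcommand{\cC}{{\mathcal C}}
\newcommand{\cD}{{\mathcal D}}
\newcommand{\cE}{{\mathcal E}}
\newcommand{\cF}{{\mathcal F}}
\newcommand{\cG}{{\mathcal G}}
\newcommand{\cK}{{\mathcal K}}
\newcommand{\cO}{{\mathcal O}}
\newcommand{\cP}{{\mathcal P}}
\newcommand{\cQ}{{\mathcal Q}}
\newcommand{\cR}{{\mathcal R}}
\newcommand{\cS}{{\mathcal S}}
\newcommand{\cX}{{\mathcal X}}
\newcommand{\cZ}{{\mathcal Z}}
\newcommand{\bA}{{\mathbf A}}
\newcommand{\bB}{{\mathbf B}}
\newcommand{\Sp}{\operatorname{Sp}}
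\newcommand{\SL}{\operatorname{SL}}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Tor}{\operatorname{Tor}}
\newcommand{\Gr}{\operatorname{Gr}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{theoremvoid}{Theorem}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem*{notation}{Notation}
\numberwithin{equation}{section}

\begin{document}
\addtocounter{section}{-1}

\title[Purity in Harer's range]
{Purity of the Cohomology with Symplectic Coefficients
of the Moduli Space of Curves in Harer's Range}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\V$ be the local system on $\M_g$ attached to a rational
representation of $\Sp_{2g}$, and let $\Mtil_g$ be the Satake
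compactification. We prove that $IH^k(\Mtil_g;\V)\to H^k(\M_g;\V)$ is
surjective, and that $H^k(\M_g;\V)$ is pure, for every $\V$ whenever
$3k\le 2g-2$. This was known for $k=2$, $g\ge6$ by work of Kabanov, and
in general for $g\ge 4k+4$. Purity holds in the same range for curves
with marked points and tangent vectors, and in that generality the slope
$2/3$ is optimal. The range grows with the first row of the highest
weight, up to $k\le g-2$.
\end{abstract}

\maketitle

\section{Introduction}

Let $\M_{g,r}^s$ be the moduli space of smooth projective curves of
genus $g$ with $s$ marked points and $r$ marked non-zero tangent
vectors. For a dominant weight $\la=a_1\la_1+\dots+a_g\la_g$ of
$\Sp_{2g}$ put
$$
|\la|=a_1+2a_2+\dots+ga_g,\qquad d(\la)=a_1+a_2+\dots+a_g .
$$
These are the size and the first row of the corresponding partition. The
irreducible representation $V(\la)$ defines a variation of Hodge
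structure $\V(\la)$ of weight $|\la|$ on $\M_{g,r}^s$.

Kabanov \cite{kabanov} compared $H^k(\M_g;\V(\la))$ with the
intersection cohomology of the Satake compactification $\Mtil_g$. He
showed that they agree for $k=1$, $g\ge3$ and for $k=2$, $g\ge 6$, and
deduced that these groups are pure. His bounds do not depend on $\la$,
which is what the applications to the Torelli group require. We extend
his results to the whole of Harer's stable range.

\begin{theoremvoid}
(cf.\ Cor.~\ref{cor:ih}) If $g\ge2$ and $3k\le 2g-2$, then for every
$\la$ the map
$$
IH^k(\Mtil_g;\V(\la))\to H^k(\M_g;\V(\la))
$$
is surjective. For $k=2$ it is an isomorphism for all $g\ge4$.
\end{theoremvoid}

\begin{theoremvoid}
(cf.\ Th.~\ref{thm:main}) For all $r,s\ge0$ the mixed Hodge structure on
$H^k(\M^s_{g,r};\V(\la))$ is pure of weight $k+|\la|$ provided that
$$
k\le g-2\qquad\text{and}\qquad 3k\le 2g-4+\max\{2,d(\la)\}.
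$$
\end{theoremvoid}

In degrees above two, purity has so far been obtained from homological
stability, because the stable cohomology is pure
\cite{looijenga:stable}, \cite{mw}. The usual stable range is roughly
$3k<2(g-|\la|)$ \cite{boldsen}, \cite{gkrw}, and is empty for large
$\la$. Miller, Patzt, Petersen and Randal-Williams \cite{mpprw} found a
stable range independent of $\la$. It gives purity for $g\ge 4k+4$, the
best uniform bound that we know of in the literature. They also observe
that no uniform stable range can have slope greater than $1/3$. Thus our
theorems cover many groups that are not stable.

The bound $3k\le 2g-2$ is sharp for $k=1$ and $k=2$. The group
$H^1(\M_2;\V(2\la_2))$ has weight $6$ \cite{watanabe}, and the cubic
relations in the genus three Torelli Lie algebra \cite{hain} show that
some $H^2(\M_3;\V(\la))$ is not pure. We also show that
$H^{2m+1}(\M_{3m+1,2};\Q)$ is not pure, so the slope $2/3$ cannot be
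increased in the second theorem. That example uses two tangent vectors.
For $\M_g$ itself we expect purity for all $\la$ and all $k\le g-2$. We
do not prove this, except when $d(\la)$ is large; for instance the second
theorem gives it for $d(\la)\ge k$.

The proof has three steps. Like Kabanov, we restrict classes to the link
of the locus of curves whose Jacobian has an elliptic factor $E$. We use
all curves of compact type with a component $E$, and not only the generic
ones. The first step shows that this restriction is injective for
$k\le g-2$. It rests on a connectivity theorem for homologous curves and
arcs (Section~\ref{sec:complexes}), and on Gaifullin's theorem
\cite{gaifullin} that the cohomology of the Torelli group is algebraic in
these degrees.

In the second step we map the link to a symmetric power of $E$ and
estimate the weights in the Leray spectral sequence
(Section~\ref{sec:link}). Assuming purity in lower genus, an impure class
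can involve only few factors $H^1(E)$. This bounds $d(\la)$, and in
Harer's range it leaves only $d(\la)\le1$. The step is modelled on
Gaifullin's bound for $d(\la)$ by means of homologous curves. It uses the
vanishing line for $E_2$-cells of Galatius, Kupers and Randal-Williams
\cite{gkrw}, expressed through sheaves on symmetric powers in the manner
of \cite{ks}.

The third step treats $d(\la)\le1$, that is, exterior powers
(Section~\ref{sec:ext}). Their homology in all genera is a module over a
polynomial ring in two variables, and the stable homology is a
homogeneous vector bundle on ${\mathbb P}^1$. We compare the two by local
cohomology, a point of view on stability taken from \cite{ss}.

\section{Basic facts about the moduli space of curves}
\label{sec:facts}

We regard moduli spaces as stacks, so that the cohomology of
$\M^s_{g,r}$ is that of the mapping class group $\Ga^s_{g,r}$. Tangent
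vectors correspond to boundary circles. Mixed Hodge structures (MHS) are
defined by Saito's theory \cite{saito}, applied on finite covers. If $\V$
has weight $w$, then $H^k(\M^s_{g,r};\V)$ has weights at least $k+w$. We
say that its graded quotient of weight $k+w+e$ has {\it excess} $e$.
Restriction to the mapping class groups of the pieces cut out by
separating curves is a morphism of MHSs, since it is specialization to
the punctured normal bundle of a boundary stratum.

\begin{notation}
Functors on sheaves are derived. We write $H$ for the standard
representation of $\Sp_{2g}$, $\omega\in\Lambda^2H$ for the symplectic
form, and $U_d$ for the $d$th symmetric power of the standard
representation of $\SL_2$. The restriction of $V(\la)$ to
$\SL_2\times\Sp_{2g-2}$ has a non-zero summand $U_{d(\la)}\boxtimes W$.
\end{notation}

We use the following results.

\begin{theorem}[Gaifullin \cite{gaifullin}]
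\label{thm:gai}
For $q\le g-2$ the $q$th rational cohomology of the Torelli group of a
closed surface of genus $g$ is a finite dimensional algebraic
representation of $\Sp_{2g}(\Z)$.
\end{theorem}

\begin{theorem}[Borel \cite{borel}, with the range of \cite{tshishiku}]
\label{thm:borel}
Let $g\ge2$, $p<g$, and let $M$ be an algebraic representation. Then
$H^p(\Sp_{2g}(\Z);M)=H^p(\Sp_\infty(\Z);\Q)\otimes M^{\Sp_{2g}}$.
\end{theorem}

\begin{theorem}[\cite{kawazumi}, \cite{km}, \cite{mw}; see also
\cite{krw}]
\label{thm:stable}
The stable cohomology $H^\bullet(\Ga_{\infty,1};\Lambda^\bullet H)$ is
the polynomial algebra on the twisted Miller--Morita--Mumford classes
$$
\kappa_{m,j}\in H^{2m+j-2}(\Ga_{\infty,1};\Lambda^jH),\qquad
2m+j\ge2,\quad (m,j)\ne(1,0).
$$
They are additive under boundary connected sum. Regard them as
alternating tensors. Contracting two indices of $\kappa_{m,j}$ gives
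$\pm\kappa_{m+1,j-2}$ if $2m+j>2$. Contracting an index of
$\kappa_{m,j}$ with one of $\kappa_{m',j'}$ gives
$\pm\kappa_{m+m',j+j'-2}$.
\end{theorem}

For $\Ga_{\infty,r}$ one adjoins $r-1$ further polynomial generators in
$H^1(\Ga_{\infty,r};H)$, the Abel--Jacobi classes of differences of
marked points. Indeed, the stable cohomology with coefficients in the
exterior algebra on the homology of the bordered surface does not depend
on $r$ \cite{ivanov}. The Koszul spectral sequence which compares these
coefficients with $\Lambda^\bullet H$ degenerates by parity. All these
generators come from algebraic cycles on the universal Jacobian. Hence
{\it stable classes have excess zero in every genus}.

\begin{lemma}
\label{lem:res}
Let $g\ge2$. Let $G\subset\Ga_{g+1,r}$ be the stabilizer of two integral
homology classes $x,y$ of the closed surface with $x\cdot y=1$. Let $V$
be an irreducible representation of $\Sp_{2g+2}$, and $V'$ a non-zero
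$\Sp_{2g}$-quotient of it. Then $H^k(\Ga_{g+1,r};V)\to H^k(G;V')$ is
injective for $k\le g-1$.
\end{lemma}

\begin{proof}
Let $T$ be the kernel of $\Ga_{g+1,r}\to\Sp_{2g+2}(\Z)$. It is an
extension of the Torelli group by a framed pure braid group of the
surface, whose cohomology has algebraic composition factors. So
$M=H^q(T;\Q)$ is algebraic for $q\le g-1$ by Theorems~\ref{thm:gai}
and~\ref{thm:borel}. Let $I$ be the algebraic representation of
$\Sp_{2g+2}$ induced from $V'$. It has $V$ as a direct summand, and
$(M\otimes I)^{\Sp_{2g+2}}=(M\otimes V')^{\Sp_{2g}}$. By
Theorem~\ref{thm:borel}, the map $H^\bullet(\Ga_{g+1,r};I)\to
H^\bullet(G;V')$ induces an isomorphism on the terms $E_2^{p,q}$ with
$p+q\le g-1$ of the Hochschild--Serre spectral sequences for $T$. It is
therefore injective in these degrees.
\end{proof}

\section{Complexes of curves and arcs}
\label{sec:complexes}

The aim of this section is Theorem~\ref{thm:grid}. The main ingredient is
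Theorem~\ref{thm:hom}, whose closed case was stated by Minahan
\cite{minahan} and is used in the proof of Theorem~\ref{thm:gai}. Putman
\cite[\S1.2]{putman} points out a gap in Minahan's proof, caused by the
regions that we call beads, and reports that Gaifullin has repaired it.
We need the case of arcs as well, and prove both together. We keep the
strategy of \cite{hm}, \cite{minahan}: Morse theory on the complex of
cycles of \cite{bbm}, with descending links studied through arc
complexes.

\begin{notation}
For a complex or poset $K$ we write $\rho(K)\ge n$ if
$\widetilde H_i(K;\Z)=0$ for $i\le n-2$. Thus $\rho(\emptyset)=0$ and
$\rho(K*K')\ge\rho(K)+\rho(K')$. Suppose that $K$ is obtained from $K'$
by successively attaching joins $\delta*K_\delta$ along
$\partial\delta*K_\delta$. We call these simplices $\delta$ {\it bad}.
Then
\begin{equation}
\label{eq:bad}
H_i(K,K')=0\quad\text{for}\quad
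i<\min_\delta\,(\dim\delta+\rho(K_\delta)).
\end{equation}
\end{notation}

\begin{definition}
A {\it cobordism} is a compact oriented surface $Y$ whose boundary
circles are divided into inputs and outputs. We allow one exceptional
circle, made of an input interval, an output interval and two {\it
sides}. Every component must be trivial (a product) or have negative
Euler characteristic once the sides are glued together. A {\it level} is
an isotopy class of $1$-manifolds $M$ which cut $Y$ into a composite of
two cobordisms $Y_-$ and $Y_+$. Levels are ordered by inclusion of $Y_-$.
A {\it bead} is a connected cobordism with one input and one output.
\end{definition}

If $Y$ has total genus $g$, $c$ components, $a$ inputs and $b$ outputs,
put
$$
m(Y)=g+a-c,\qquad s(Y)=g+b-c .
$$
Both numbers are additive under composition.

For a bead $Y$, possibly with punctures, let $\cS(Y)$ be the poset of
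connected levels other than the input and the output.

\begin{lemma}
\label{lem:bead}
If $Y$ is a bead of genus $g$ with $n$ punctures, then
$\rho(\cS(Y))\ge g+n-1$.
\end{lemma}

\begin{proof}
Let $g+n\ge1$ and add a puncture. The vertices which cut off only the new
puncture are pairwise non-adjacent. The other vertices span a complex
which maps to $\cS(Y)$ with trees as fibers, and the link of each vertex
of the first kind is a section of this map (cf.\
\cite[\S2]{looijenga:sep}). So the new complex is homotopy equivalent to
the join of $\cS(Y)$ with a non-empty set. It remains to treat $n=0$,
$g\ge2$.

If $Y$ has sides, this is the connectivity of the $E_1$-splitting complex
\cite[\S4]{gkrw}. Otherwise we induct on $g$. The complex of all
separating curves on a surface of genus $h$ has $\rho\ge h-1$ if there is
one boundary circle, and $\rho\ge h$ if there are two
\cite[Th.~1.1, Th.~1.5]{looijenga:sep}. Build this complex for $Y$ from
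$\cS(Y)$. The bad simplices consist of $l$ curves which cut off disjoint
subsurfaces of genera $h_1,\dots,h_l$ away from $\partial Y$. Here
$K_\delta$ is the join of the complexes of these subsurfaces with the
poset of the remaining bead. Hence
$\rho(K_\delta)\ge\sum(h_i-1)+(g-\sum h_i+l-1)=g-1$, and
\eqref{eq:bad} gives the claim.
\end{proof}

Suppose that colored points are marked on the boundary of a surface $Y$.
Let $\cX(Y)$ be the complex of systems of arcs which separate no
component of $Y$, each arc joining points of different colors. Put
$n(Y)=\sum(2g_i+a_i-1)$. The sum is over the components with at least two
colors, $g_i$ is the genus, and $a_i$ is the number of boundary circles
with marked points.

\begin{lemma}
\label{lem:arcs}
We have $\rho(\cX(Y))\ge n(Y)$. If $Y$ is a cobordism marked on its
inputs and $M$ is a level, then the subcomplex $\cX_M\subset\cX(Y)$ of
systems lying in $Y_-$ has $\rho(\cX_M)\ge n(Y_-)$.
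\end{lemma}

\begin{proof}
For the first claim (cf.\ \cite[Th.~2.6]{putman}) let $Y$ be connected,
and fix a color. The arcs with an end of this color span a subcomplex
with $\rho\ge n(Y)$, by Harer's theorem \cite[Th.~4.8]{wahl}. The systems
$\delta$ of other arcs are bad. Cutting along $\delta$ lowers $n$ by
$\dim\delta+1$, so Harer's theorem and \eqref{eq:bad} apply.

For the second claim build $\cX_M$ from $\cX(Y_-)$. A system $\delta$ is
bad if each of its arcs borders two different components of
$Y_--\delta$. Then $K_\delta=\cX(Y_--\delta)$, and an Euler
characteristic count gives $n(Y_--\delta)\ge n(Y_-)-\dim\delta$.
\end{proof}

Let $\cD(Y)$ be the poset of levels with fewer than $b$ components, where
$b$ is the number of outputs. It is empty for a bead. It is contractible
if $a<b$, since it then has a least element. Moreover
\begin{equation}
\label{eq:join}
\cD(Y'\sqcup Y'')\simeq\cD(Y')*\cD(Y'').
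\end{equation}
Indeed, the poset of all levels is a cone with the top level as apex. The
number of components minus $b$ extends to a homogeneous piecewise linear
function $f$ on it, and $\cD\simeq\{f<0\}$. For a disjoint union the
cones multiply and the functions add. Covering $\{f'+f''<0\}$ by the sets
where $f'<0$ and where $f''<0$ gives \eqref{eq:join}. If $a=b$, the
bottom level may be used as apex instead.

\begin{proposition}
\label{prop:desc}
If every component of $Y$ has at least two outputs, then
$\rho(\cD(Y))\ge s(Y)$.
\end{proposition}

\begin{proof}
A {\it marking} of such a $Y$ consists of one or two points on each
input, all of different colors, with at least two points on each
component. Call a level {\it reduced} if every non-trivial component of
$Y_-$ has at least two marked points. Let $\cP(Y)\subset\cD(Y)$ consist
of the reduced levels other than the bottom one. By induction on
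$m(Y)+s(Y)$ we prove
\begin{itemize}
\item[(A)] the proposition;
\item[(B)] if $Y$ is marked and $a<b$, then $\rho(\cP(Y))\ge m(Y)$.
\end{itemize}
In (A) we may assume by \eqref{eq:join} that $Y$ is connected and
$a\ge b\ge2$. We then mark one point on each input.

There are two order preserving operations on levels, neither of which
increases the number of components. The first discards the components of
$Y_-$ with fewer than two marked points, keeping a collar of the inputs.
It lowers the level, and shows that $\cD(Y)\simeq\cP(Y)$ in case (A). The
second adds to $Y_-$ the components of $Y_+$ with fewer than two outputs,
keeping a collar of the outputs. It raises the level. It also preserves
reducedness, because every component of $Y$ has two outputs. So it is a
deformation retraction of $\cP(Y)$, and of each upper set in $\cP(Y)$,
onto its fixed points. Let $\cP'$ be the set of fixed points.

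Let $\cZ$ be the complex whose simplices consist of a chain in $\cP'$ and
a system $\delta\in\cX(Y)$ lying below the chain. Either part may be
empty.

First build $\cZ$ from $\cX(Y)$. The bad simplices are the vertices
$M\in\cP'$, taken in decreasing order, and $K_M=\cX_M*\cP'_{>M}$. Mark
$Y_+$ as follows. An input which lies over a trivial component of $Y_-$
inherits its marked points, and every other input receives two. Then
$\cP'_{>M}\simeq\cP(Y_+)$, and (B) applies to $Y_+$ once its trivial
components are dropped. With Lemma~\ref{lem:arcs} we get
$\rho(K_M)\ge m(Y_-)+m(Y_+)=m(Y)$. Since also $\rho(\cX(Y))\ge m(Y)$, it
follows that $\rho(\cZ)\ge m(Y)$.

Next build $\cZ$ from $\cP'$, the bad simplices being all
$\delta\in\cX(Y)$. Let $Y_\delta$ be the complement of a neighborhood of
$\delta$ and the inputs. The two operations show that
$K_\delta\simeq\cD(Y_\delta)$. The cobordism $Y_\delta$ has the same
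number of components and the same outputs as $Y$, and each arc lowers the
genus by at most one. In case (A) the first arc joins different inputs,
so it does not lower the genus. By induction and \eqref{eq:bad},
$H_i(\cZ,\cP')$ vanishes for $i<s(Y)$ in case (A), and for $i<s(Y)-1$ in
case (B). Finally $m(Y)\ge s(Y)$ in case (A), and $m(Y)\le s(Y)-1$ in
case (B). This proves both statements.
\end{proof}

Let $h\ge1$. Let $\Sigma$ be either a closed surface of genus $h+1$ with
a primitive homology class $y$, or a surface of genus $h$ with two
boundary circles and the relative class $y$ of an arc joining them. Let
$\cC_y(\Sigma)$ be the complex of disjoint simple curves, respectively
arcs, in the class $y$. Ends of arcs may move along the boundary. This
complex has dimension $h-1$.

\begin{theorem}
\label{thm:hom}
We have $\rho(\cC_y(\Sigma))\ge h$.
\end{theorem}

\begin{proof}
Let $\cK$ be the space of positively weighted systems of disjoint,
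non-parallel, essential oriented curves and arcs which represent $y$. All
arcs run from the first boundary circle to the second.

This space is contractible, by the argument of \cite{bbm}. Triangulate
$\Sigma$, and consider the convex set of real cocycles dual to $y$ which
do not change sign along a boundary circle. Each integrates to a
piecewise affine map $f:\Sigma\to\R/\Z$. Average the level sets
$f^{-1}(\theta)$, after deleting inessential circles and cancelling
opposite ones. This is a continuous map from the convex set to $\cK$. For
a suitable triangulation it has a section over any given finite
subcomplex, by cocycles supported on thin bands around geodesics.

Such a map $f$ also writes each point of $\cK$ as a convex combination of
its level sets. This triangulates $\cK$. The vertices are the integral
points, with weights viewed as parallel copies. A simplex $\tau$ is a
cyclic sequence of them which cuts $\Sigma$ into non-trivial cobordisms
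$W_i$. We call the non-trivial components of the $W_i$ the {\it regions}
of $\tau$. Let $\cK_k$ be the full subcomplex on the vertices with at
most $k$ components. As $\cK_1=\cC_y(\Sigma)$, it suffices to show that
$H_i(\cK_k,\cK_{k-1})=0$ for $i<h$ and $k\ge2$.

There is a spectral sequence converging to these groups. Its first page
is the complex of chains on the simplices $\tau$ all of whose vertices
have $k$ components, with coefficients in
$$
Q_\bullet(\tau)=\widetilde H_{\bullet-1}\big(\cD(W_0)*\cD(W_1)*\cdots\big).
$$
By \eqref{eq:join}, $Q(\tau)=0$ unless every region has as many inputs as
outputs, so we keep only such $\tau$. Let $\Theta(\tau)$ be the set of
regions which are not beads. It is non-empty, since $\Sigma$ is
connected, $y$ is primitive and $k\ge2$. Passing to a face merges
regions, and a member of $\Theta$ never becomes part of a bead. So either
$\Theta$ is unchanged, or $s(\Theta)$ grows, or $s(\Theta)$ is unchanged
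and $\Theta$ has fewer members. We filter accordingly, and may therefore
fix $\Theta$.

The complement of $\Theta$ consists of beads. Let $Y_1,\dots,Y_l$ be the
non-trivial ones. The open simplices with the given $\Theta$ fill out the
product of an open cell with the spaces
$\R\times(\text{open cone on }\cS(Y_i))$. The cell records the total
weight on each bead, and the other factors record how it is distributed.
By Lemma~\ref{lem:bead} the chains on these open simplices have homology
only in degrees at least $\sum s(Y_i)$.

The system $Q$ is locally constant on this contractible set. Indeed, if a
vertex is dropped without changing $\Theta$, then two of the $W_i$ are
composed, and each component of the composite which is not a bead comes
from just one of them. By \eqref{eq:join} the induced map on $Q$ is an
isomorphism. By Proposition~\ref{prop:desc}, $Q$ lies in degrees at least
$s(\Theta)$. Since $s(\Theta)+\sum s(Y_i)=h$, the theorem follows.
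\end{proof}

Now let $\Sigma$ be closed of genus $g+1$, and let $x\cdot y=1$. Let
$\cG\subset\cC_x(\Sigma)\times\cC_y(\Sigma)$ be the union of the cells
$\alpha\times\beta$ in which every curve of $\alpha$ meets every curve of
$\beta$ exactly once.

\begin{theorem}
\label{thm:grid}
We have $\rho(\cG)\ge g$.
\end{theorem}

\begin{proof}
A $p$-simplex $\alpha$ of $\cC_x$ cuts $\Sigma$ into beads
$Y_0,\dots,Y_p$ of genera $h_i\ge1$, with $\sum h_i=g$. Weighted arc
systems in the $Y_i$ are glued by $p+1$ real twists, and one linear
condition on the twists makes the class equal to $y$. So the fiber of
$\cG\to\cC_x$ over $\alpha$ is an $\R^p$-bundle over
$\prod\cC_y(Y_i)$.

Consider the Leray spectral sequence. By Theorem~\ref{thm:hom} the
homology of $\cC_y(Y_i)$ is the sum of the class of a base point and a
free reduced part in degree $h_i-1$. Hence the first page is a sum over
simplices with a set of distinguished beads, those in which the reduced
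part is taken. A face map which merges a distinguished bead with a
neighbor is zero for degree reasons. So the first page splits, as a
complex, according to the set of distinguished beads.

The empty set contributes the chains of $\cC_x$, and $\rho(\cC_x)\ge g$.
Suppose that $l\ge1$ beads are distinguished, and that the non-trivial
gaps between them have genera $g_1,\dots,g_{l'}$. The other curves of
$\alpha$ subdivide the gaps. By Lemma~\ref{lem:bead} this summand has
homology only in degrees at least
$(l+l'-1)+\sum(h_i-1)+\sum(g_j-1)=g-1$.
\end{proof}

\section{The link of the elliptic stratum}
\label{sec:link}

A {\it type} is a pair $t=(h,S)$ of a genus and a finite set of labels.
Types with disjoint label sets can be added, and we put $|t|=h+|S|$. Let
$\Ga_t=\Ga_{h,|S|+1}$, the boundary circles being indexed by $S$ and a
root.

Fix an elliptic curve $E$ and a type $t\ne0$. Let $Z_t$ be the reduced
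stack of stable maps $C\to E$ of degree one, where $C$ has compact type,
genus $h+1$, and marked tangent vectors indexed by $S$. Such a curve
consists of $E$ and some tails. Let $\iota$ be the map from $Z_t$ to the
moduli space of curves of compact type, and $j$ the inclusion of
$\M_{h+1,|S|}$ in that space. The {\it link} $N_t^\ast$ is the pull-back
under $\iota$ of the real oriented blow-up along the boundary. A
representation $W$ of $\Sp_{2h}$ defines a variation $\W$ on $Z_t$,
through the Jacobians of the tails. Hence
$$
H^\bullet(N_t^\ast;\W)=H^\bullet(Z_t;\iota^\ast j_\ast\Q\otimes\W)
$$
carries a MHS. When $E$ varies, $\SL_2(\Z)$ acts on it and preserves the
weight filtration.

\begin{lemma}
\label{lem:inj}
Let $t=(g,S)$ with $g\ge2$ and $|S|=r$. Let $V$ be an irreducible
representation of $\Sp_{2g+2}$, and $U_d\boxtimes W$ a non-zero summand
of its restriction. For $k\le g-1$ the morphism of MHSs
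$$
H^k(\M_{g+1,r};\V)\to \Sym^dH^1(E)\otimes H^k(N_t^\ast;\W)
$$
is injective, and its image is fixed by $\SL_2(\Z)$.
\end{lemma}

\begin{proof}
The image is fixed because the map is defined in families. The group $E$
acts on $N_t^\ast$ by translations. The sum of the attaching points of
the tails, weighted by genus, is a map to $E$ which is an isogeny on each
orbit. By the Leray--Hirsch theorem we may replace $N_t^\ast$ by
$N_t^\ast/E$.

Let $x,y$ and $G$ be as in Lemma~\ref{lem:res}. Let $\cQ$ be the poset of
systems of separating curves on the closed surface which have a
complementary component of genus one carrying $x$ and $y$. The faces of
the bordified Teichm\"uller space are contractible, so the union of the
open faces indexed by $\cQ$ is equivalent to $\cQ$. It fibers over the
upper half plane by the modulus of the genus one component. It follows
that $N_t^\ast/E$ is the homotopy quotient of $\cQ$ by $G$.

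Taking the genus one component maps $\cQ$ to a poset $\cQ'$ of
subsurfaces. This map is an equivalence, because the systems whose
component contains a given subsurface are contracted by adjoining the
boundary of that subsurface. A cell of $\cG$ also determines an element
of $\cQ'$, namely a neighborhood of its curves with the complementary
discs filled in. So the restriction $H^k(G;W)\to H^k_G(\cG;W)$ factors
through $H^k(N_t^\ast/E;\W)$. It is injective for $k\le g-1$ by
Theorem~\ref{thm:grid}. Now apply Lemma~\ref{lem:res}.
\end{proof}

Gluing along the roots makes the spaces $B\Ga_t$ into an $E_2$-algebra
graded by types. In type $t$, its bar construction is the based homotopy
quotient by $\Ga_t$ of the double suspension of $\cS(Y)$, where $Y$ is a
bead with sides, of genus $h$, with $|S|$ punctures \cite{gkrw},
\cite{gkrw:cell}. A second bar construction raises the connectivity by
one. As in \cite[\S3]{gkrw}, Lemma~\ref{lem:bead} therefore gives the
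following.

\begin{lemma}
\label{lem:line}
With symplectic coefficients, the double bar construction has no homology
of type $t\ne0$ in degrees $\le|t|$. Equivalently, the $E_2$-homology of
type $t$ lies in degrees $\ge|t|-1$. \qed
\end{lemma}

Consider families $A=(A_t)$ of graded algebraic representations of the
groups $\Sp_{2h}$, and put $A_t(W)=\Hom_{\Sp_{2h}}(W,A_t)$. They form a
semisimple symmetric tensor category, in which $(A\otimes A')_t$ is the
sum of the representations induced from $A_{t'}\boxtimes A'_{t''}$ over
$t'+t''=t$. Define a family $R$ by
$$
R_t(W)=\big(\Gr^W H^\bullet(\Ga_t;W)\big)^\vee .
$$
Gluing makes $R$ a graded-commutative algebra, bigraded by the degree $q$
and the excess $e$. Let $F\subset R$ be the ideal of positive excess.

Let $X_t=\Sym^hE\times E^S$. Its points are configurations of distinct
points of $E$, labelled by non-zero types $t_1,\dots,t_l$ with sum $t$. A
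commutative algebra $A$ and a representation $W$ define a sheaf on $X_t$.
Its stalk at such a configuration is the dual of
$(A_{t_1}\otimes\dots\otimes A_{t_l})(W)$, and its generization maps are
dual to multiplication. Let $\cR=\bigoplus\cR^{q,e}$ be the sheaf defined
by $R$. The positions of the tails and marked points give a map
$\pi:N_t^\ast\to X_t$. Put $\cF=\pi_\ast\W$. Let $o\in X_t$ be the
configuration concentrated at the origin.

\begin{lemma}
\label{lem:sheaf}
The complex of mixed Hodge modules $\cF$ has a finite filtration,
refining the standard truncation, with graded pieces $\cR^{q,e}[-q]$. Its
costalk at $o$ has no cohomology in degrees $\le|t|$.
\end{lemma}

\begin{proof}
Allowing tails which are not of compact type adds only a boundary to
$N_t^\ast$. This does not change $\cF$, and it makes $\pi$ proper. The
fiber of $\pi$ is equivalent to $\prod B\Ga_{t_i}$, and $\pi$ is a
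product over each stratum because the tangent bundle of $E$ is trivial.
When points collide, the corresponding surfaces are glued. So the
cohomology sheaves of $\cF$ are constant MHSs along the strata, and their
weight graded quotients are the $\cR^{q,e}$. The standard truncation is
compatible with Hodge theory by \cite[4.6]{saito}.

Near $o$ the link is the space of configurations in a disc with labels in
our $E_2$-algebra. Hence the costalk computes the cohomology of the
double bar construction, and Lemma~\ref{lem:line} applies.
\end{proof}

Choose a minimal model $(\Sym L,d)\to R$, compatible with the polarizable
Hodge structures. Besides its type, degree and excess, a generator has a
{\it length} $p\ge1$, which is one more than its degree in the
resolution. Then $\Tor^R(\Q,\Q)=\Sym(L[1])$, and the generators of length
$p$ lie in $\Tor_p$. The model gives a resolution of $\cR$ whose terms
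are sums of direct summands of the sheaves
\begin{equation}
\label{eq:res}
(L_{t_1}\otimes\dots\otimes L_{t_m})(W)^\vee\otimes\nu_\ast\Q_{E^m},
\qquad \nu(z_1,\dots,z_m)=\textstyle\sum t_iz_i .
\end{equation}

For the rest of this section we fix $g\ge2$ and make the following
inductive assumption.
\begin{equation}
\label{eq:hyp}
\text{If $F$ is non-zero in genus $h\le g$ and degree $q$, then }
2h\le3q+1 .
\end{equation}

\begin{lemma}
\label{lem:gen}
If $L$ has a generator of genus $h\le g$, degree $q$ and length $p$, then
$2h\le3q+2p$. If its excess is positive, the inequality is strict.
\end{lemma}

\begin{proof}
We induct on $|t|$. Multiplication by the excess is a derivation
$R\to F$. On the bar complex of $R$, multiplication by the total excess
therefore factors through the complex of bar words with one distinguished
letter in $F$. So the part of $\Tor^R_p$ of positive excess is a
subquotient of
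$\bigoplus_{i+j=p-1}\Tor^R_i\otimes F\otimes\Tor^R_j$. By induction and
\eqref{eq:hyp} it satisfies $2h\le 3q+1+2(p-1)$, as required.

Now take a generator of excess zero. Compute the costalk of $\cF$ at $o$,
filtering first as in Lemma~\ref{lem:sheaf} and then by the number $m$ in
\eqref{eq:res}. The costalk of $\nu_\ast\Q_{E^m}$ is $\Q(-m)[-2m]$. We
obtain a spectral sequence of MHSs which starts from the dual of
$\Sym(L[2])$. A monomial with $m$ factors, of total length $P$, degree
$Q$ and excess $e$, has cohomological degree $Q+P+m$. Its weight exceeds
that of $\W$ by $Q+e+2m$.

If our generator survives, then $q+p+1>h$ by Lemma~\ref{lem:sheaf}, which
suffices. Otherwise it cancels against a monomial of the same weight with
$(m,e)\ne(1,0)$. Then $Q=q+2-2m-e<q$. Differentials do not increase $Q$,
so the monomial is the target, and $P=p+m+e$. Hence
$$
3Q+2P=3q+2p+6-4m-e .
$$
If $m\ge2$, then $2h\le 3Q+2P$ by induction. If $m=1$, then $e\ge1$ and
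$2h\le3Q+2P-1$ by the first paragraph. In both cases $2h\le3q+2p$.
\end{proof}

\begin{lemma}
\label{lem:glob}
Let $t$ have genus $g$. If $e>0$ and $H^a(X_t;\cR^{q,e})\ne0$, then
$2g\le3q+2a+1$.
\end{lemma}

\begin{proof}
Let $X'\subset E\times X_t$ be the space of configurations with one
distinguished point. Define a sheaf $\cR'$ on $X'$ in the same way as
$\cR$, but with $F$ in place of $R$ at the distinguished point. The
derivation $R\to F$ and the inclusion $F\subset R$ factor multiplication
by the excess on $\cR$ through the direct image of $\cR'$ under the
finite map $X'\to X_t$. So it suffices to bound $H^\bullet(X';\cR')$.

Translate the distinguished point to the origin, and stratify by its type
$t'$. We see that $H^\bullet(X';\cR')$ is built from tensor products of
$H^\bullet(E)$, the dual of $F_{t'}$, and the compactly supported
cohomology of $\cR$ on configurations in $E-\{0\}$. By \eqref{eq:res} the
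last factor is a subquotient of the dual of
$\Sym(L\otimes\widetilde H_\bullet(E))$. In it a generator of length $p$
contributes at least $(p-1)+1=p$ to $a$. Now add the inequalities of
\eqref{eq:hyp} and Lemma~\ref{lem:gen}.
\end{proof}

\begin{proposition}
\label{prop:width}
Assume \eqref{eq:hyp}. If $k\le g-1$ and $H^k(\M_{g+1,r};\V(\la))$ is not
pure, then $3k\ge 2g-1+d(\la)$.
\end{proposition}

\begin{proof}
Put $d=d(\la)$, choose a summand $U_d\boxtimes W$ of $V(\la)$, and give
$\W$ the weight $w=|\la|-d$. By Lemma~\ref{lem:inj}, $U_d$ is a
composition factor of the $\SL_2(\Z)$-module $\Gr^W_iH^k(X_t;\cF)$ for
some $i>k+w$. As $X_t$ is projective, $H^a(X_t;\cR^{q,0})$ has weights at
most $a+q+w$. Hence $U_d$ occurs in some $H^a(X_t;\cR^{q,e})$ with $e>0$
and $a+q=k$.

The group $\SL_2(\Z)$ acts here only through its action on the torus $E$,
since rotating a tail acts trivially on its cohomology. By \eqref{eq:res}
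the composition factors occur in the groups $H^i(E^m)$ with $i\le a$.
Thus $d\le a$, and Lemma~\ref{lem:glob} gives $2g\le 3k-d+1$.
\end{proof}

\section{Exterior powers}
\label{sec:ext}

In this section we use complex coefficients and prove the following
statement.

\begin{proposition}
\label{prop:ext}
If $r\ge1$ and $3k\le2g-2$, then $H^k(\Ga_{g,r};\Lambda^jH)$ is spanned
by stable classes for every $j$. In particular it is pure.
\end{proposition}

Put $A_{g,k}=H_k(\Ga_{g,1};\Lambda^\bullet H)$ and
$B_{g,k}=H_k(\Ga_{g,r};\Lambda^\bullet H)$. Gluing makes $A$ an algebra
and $B$ an $A$-module. The algebra is graded-commutative for the sum of
the homological and exterior degrees. The elements $1$ and $\omega$ give
a basis $\sigma_0,\sigma_1$ of $A_{1,0}$, and multiplication by
$\sigma_0$ is the stabilization map.

The Lefschetz decomposition
$\Lambda^\bullet H=\bigoplus_n V(\la_n)\otimes U_{g-n}$, where $\la_0=0$,
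defines an action of $\SL_2$ compatible with products. So the graded
$\C[\sigma_0,\sigma_1]$-modules $A_{\bullet,k}$ and $B_{\bullet,k}$
define homogeneous vector bundles $\cA^k$ and $\cB^k$ on
${\mathbb P}^1$. Their sections over $\sigma_0\ne0$ are the stable
homology groups. We call an element {\it torsion} if it defines the zero
section. We must show that $B_{g,k}$ has no torsion when $3k\le 2g-2$.

\begin{lemma}
\label{lem:bundle}
We have $\cA^1\cong U_1\otimes\cO(-2)$ and
$\cA^2\cong (U_3\oplus U_1)\otimes\cO(-3)$. The bundle
$\cB^k(\lceil3k/2\rceil)$ is globally generated.
\end{lemma}

\begin{proof}
Let $\cE^k$ be the bundle of indecomposables of the $\cO$-algebra $\cA$
in degree $k\ge1$. By Theorem~\ref{thm:stable} its fiber at $\sigma_1=0$
is dual to the span of the $\kappa_{m,j}$ with $2m+j=k+2$. The operator
$\omega\wedge$ is dual to contraction, so it acts on this fiber by a
single Jordan block. A homogeneous bundle is determined by its fiber.
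Hence $\cE^k\cong U_l\otimes\cO(-\bar j)$ for some $l$, where
$\bar j=\lceil k/2\rceil+1$ is the mean of the exterior degrees $j$.

This gives $\cA^1$. It also shows that $\cA^2$ is an extension of
$U_2\otimes\cO(-2)$ by $\Sym^2\cA^1=U_2\otimes\cO(-4)$. If the extension
were split, then $(\omega\wedge)^3$ would vanish on the fiber. But the
full contraction of $\kappa_{0,3}^2$ is, up to a non-zero factor, a sum
of $15$ terms $\pm\kappa_{2,0}$, and so it is non-zero. The only
non-split homogeneous extension is the Euler sequence tensored with
$U_2$. This gives $\cA^2$.

The subalgebra of $\cA$ generated in degrees $1$ and $2$ is a quotient of
$\Sym(\cA^2)\otimes(\cO\oplus\cA^1)$. So it has the required property.
The bundle $\cB$ is filtered by quotients of tensor products of this
subalgebra, of bundles $\cE^k$ with $k\ge3$, and of
$\cB\otimes_\cA\cO$. For $k\ge3$ we have $\bar j\le k$. The fiber of
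$\cB\otimes_\cA\cO$ in degree $k$ is dual to the monomials of degree $k$
in the Abel--Jacobi classes, so this bundle is a sum of copies of
$\cO(-k)$. On ${\mathbb P}^1$ global generation is preserved by tensor
products, quotients and extensions.
\end{proof}

\begin{lemma}
\label{lem:low}
The map $A_{2,1}\to H^0(\cA^1(2))$ is an isomorphism. If $\mu_0,\mu_1$ is
a basis of $A_{2,1}$, then
$\mu_i\mu_j\in\sigma_0A_{3,2}+\sigma_1A_{3,2}$.
\end{lemma}

\begin{proof}
The group $H^1(\Ga_2;V)$ vanishes for $V=\C$, and for $V=H$ because of
the hyperelliptic involution. For $V=V(\la_2)$ it embeds in the
equivariant homomorphisms from the Torelli group to $V$. The Torelli
group is generated by separating twists, and the stabilizer of a
separating curve fixes no non-zero vector of $V(\la_2)$. So this group
vanishes too. The kernel of $\Ga_{2,1}\to\Ga_2$ has first cohomology $H$.
Hence $\dim A_{2,1}\le2$. As $\kappa_{1,1}$ is non-zero on that kernel,
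the equivariant map to $H^0(\cA^1(2))=U_1$ is an isomorphism.

Next, $A_{3,2}\to H^0(\cA^2(3))=U_3\oplus U_1$ is onto. For $U_3$ we need
that $\kappa_{2,0}\ne0$ in genus three, which holds by \cite{boldsen}.
For $U_1$ we need a stable class with a non-zero component in
$H^2(\Ga_{3,1};V(\la_2))$. On a bounding pair map with homology class $v$
the class $\kappa_{1,1}$ takes a non-zero multiple of $v$. Take a
bounding pair of genus one, and a disjoint one which cuts off a pair of
pants containing the boundary. Their classes $v,v'$ are independent and
orthogonal. On the resulting abelian cycle $\kappa_{1,1}^2$ takes a
non-zero multiple of $v\wedge v'\in V(\la_2)$.

It follows that $\mu_i\mu_j-\sigma_0\eta_0-\sigma_1\eta_1$ is torsion for
suitable $\eta_0,\eta_1\in A_{3,2}$. Deligne's splitting of MHSs grades
the algebra $A$ by excess, so we may assume that this element has excess
zero. It remains to see that the classes of excess zero in
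$H^2(\Ga_{4,1};V(\la_n))$, $n\le4$, are stable. They come from the lowest
weight cohomology of the $(n+1)$st fiber power of the universal curve
over $\M_4$. Canning and Larson \cite{cl} proved that the cohomology of
the moduli space of stable curves of genus four with at most six marked
points is tautological. So this lowest weight cohomology is generated by
$\kappa$-classes, $\psi$-classes and diagonals, all of which are stable.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:ext}]
For an element of bidegree $(g,k)$ put $\phi=2g-3k$.

The chains on the groups $\Ga_t$ with coefficients in $\Lambda^\bullet H$
form an $E_2$-algebra. By formality \cite{tamarkin} it is modelled by a
differential graded Gerstenhaber algebra which is free on its
$E_2$-homology. By Lemma~\ref{lem:line} the generators satisfy
$k\ge|t|-1$, and the bracket preserves this inequality. So the underlying
commutative algebra has a minimal model whose generators satisfy it too.
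Let $\bA$ be the part of this model without labels, and $\bB$ the part
with $r-1$ given labels. Their homologies are $A$ and $B$. The
$\bA$-module $\bB$ is free on monomials with $k\ge g$, of which exactly
one has bidegree $(0,0)$.

The generators of $\bA$ with $\phi\ge-1$ are $\sigma_0,\sigma_1$ and
those of bidegrees $(2,1)$, $(3,2)$, $(1,1)$ and $(4,3)$. The products of
the $\sigma_i$ with $\bA_{1,1}$ have even exterior degree, so they are
boundaries by Lemma~\ref{lem:low}. Hence the generators of bidegree
$(2,1)$ are $\mu_0,\mu_1$. The four products $\sigma_i\mu_j$ are
independent in homology, so the generators of bidegree $(3,2)$ can be
chosen to be cycles. All elements of $\bB_{1,1}$ are cycles. By
Lemma~\ref{lem:low} there are generators $\xi_{00},\xi_{01},\xi_{11}$ of
bidegree $(4,3)$ with
\begin{equation}
\label{eq:xi}
d\xi_{ij}=\mu_i\mu_j-\sigma_0\eta^0_{ij}-\sigma_1\eta^1_{ij},
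\qquad d\eta^0_{ij}=d\eta^1_{ij}=0 .
\end{equation}
The other generators $\zeta$ of bidegree $(4,3)$ can be chosen to be
cycles modulo $\sigma_0,\sigma_1$.

Let $\bar\bA$ and $\bar\bB$ be the quotients by $\sigma_0,\sigma_1$. The
subalgebra $\mathbf K\subset\bar\bA$ generated by the $\mu_i$ and
$\xi_{ij}$ is the Koszul complex of $\mu_0^2,\mu_0\mu_1,\mu_1^2$. Its
homology has the basis
$$
1,\quad\mu_0,\quad\mu_1,\quad
\beta_0=\mu_0\xi_{01}-\mu_1\xi_{00},\quad
\beta_1=\mu_1\xi_{01}-\mu_0\xi_{11},\quad\mu_1\beta_0 ,
$$
on which $\phi$ is $0$ or $1$. The complex $\bar\bB$ is free over
$\mathbf K$ on monomials with $\phi\le0$, and those with $\phi\ge-1$ are
cycles. Filtering by the remaining monomials, we find that $H(\bar\bB)$
vanishes for $\phi\ge2$. We also find that for $\phi\ge0$ it is spanned
by products of elements of $B$ with the classes
\begin{equation}
\label{eq:list}
1,\qquad\beta_i,\qquad\zeta,\qquad\mu_1\beta_0\zeta
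\end{equation}
of $H(\bar\bA)$.

Replace $\bar\bB$ by the Koszul complex $\bB[\epsilon_0,\epsilon_1]$,
where $d\epsilon_i=\sigma_i$, and likewise for $\bar\bA$. Taking the
coefficient of $\epsilon_0\epsilon_1$ gives a map
$\partial:H(\bar\bB)_{g+2,k+2}\to B_{g,k}$ with values in the torsion. We
claim that its image is the whole torsion if $\phi(g,k)\ge2$.

Let $\mathbf T$ be the fiber of the map from $\bB$ to its \v Cech complex
for $\sigma_0,\sigma_1$. In bidegree $(g,k)$ the homology of the \v Cech
complex is an extension of $H^0(\cB^k(g))$ by $H^1(\cB^{k+1}(g))$. The
last group vanishes by Lemma~\ref{lem:bundle}, because
$g+1\ge3(k+1)/2$. So the torsion is the image of $H(\mathbf T)$. Now
$\mathbf T$ is filtered by shifted copies
$\sigma_0^{-i}\sigma_1^{-j}\bar\bB$ with $i,j\ge1$. They contribute
$H(\bar\bB)_{g+i+j,k+2}$, on which $\phi\ge2(i+j)-4$. Only $i=j=1$
remains, and this proves the claim.

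It is now enough to show that $\partial$ kills the classes
\eqref{eq:list}. In the Koszul complex $\xi_{ij}$ is represented by
$\xi_{ij}+\epsilon_0\eta^0_{ij}+\epsilon_1\eta^1_{ij}$, by
\eqref{eq:xi}. Hence $\partial\beta_i=0$. Also $\partial\zeta=0$, since
$A_{2,1}$ has no torsion. The last class in \eqref{eq:list} has genus
$12$, so it plays no role when $g=4$. We conclude already that $A_{4,2}$
has no torsion.

Represent $\zeta$ and $\mu_1\beta_0$ by cycles
$c+a_0\epsilon_0+a_1\epsilon_1$ and $c'+b_0\epsilon_0+b_1\epsilon_1$.
Then $\partial(\mu_1\beta_0\zeta)=\pm a_0b_1\pm a_1b_0$. The classes
$a_i\in A_{3,2}$ satisfy $\sigma_0a_0+\sigma_1a_1=0$. Since $\cA^2(3)$ is
trivial, they are torsion. Hence the products $\sigma_ja_i\in A_{4,2}$
vanish. The $b_i$ are sums of terms $\pm\mu_1\mu_j\eta$ with $\eta$ a
cycle. By Lemma~\ref{lem:low} they lie in $\sigma_0A+\sigma_1A$. Thus
$\partial(\mu_1\beta_0\zeta)=0$.
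\end{proof}

\section{Main theorem}
\label{sec:main}

\begin{theorem}
\label{thm:main}
Suppose that $0\le k\le g-2$ and $3k\le2g-4+\max\{2,d(\la)\}$. Then
$H^k(\M^s_{g,r};\V(\la))$ is pure of weight $k+|\la|$ for all $r,s\ge0$.
\end{theorem}

\begin{proof}
First let $r\ge1$ and $s=0$. We prove \eqref{eq:hyp} for all $g\ge2$ by
induction. It holds for $g=2$ because $H^0$ is always pure. Assume it for
$g$, and let $3k\le2(g+1)-2$. Then $k\le g-1$. If
$H^k(\M_{g+1,r};\V(\la))$ is not pure, then $d(\la)\le1$ by
Proposition~\ref{prop:width}. So $V(\la)$ is a summand of an exterior
power of $H$, which contradicts Proposition~\ref{prop:ext}. This proves
\eqref{eq:hyp}, and hence the theorem for $3k\le 2g-2$. The rest of the
range now follows from Proposition~\ref{prop:width}.

For $s\ge1$ the map $\M^{s-1}_{g,r+1}\to\M^s_{g,r}$ is a
$\C^\ast$-bundle. Its Gysin sequence
$$
H^{k-2}(\M^s_{g,r};\V)(-1)\to H^k(\M^s_{g,r};\V)\to
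H^k(\M^{s-1}_{g,r+1};\V)
$$
gives the theorem for $r+s\ge1$, by induction on $s$ and $k$. Finally,
$H^k(\M_g;\V)$ embeds in $H^k(\M_g^1;\V)$.
\end{proof}

\begin{corollary}
\label{cor:ih}
In the range of Theorem~\ref{thm:main}, and in particular for $g\ge 2$
and $3k\le2g-2$, the map $IH^k(\Mtil_g;\V(\la))\to H^k(\M_g;\V(\la))$ is
surjective. It is an isomorphism if $k\le2$ and $g\ge k+2$.
\end{corollary}

\begin{proof}
Let $i:D\to\Mtil_g$ be the inclusion of the boundary, and $IC$ the
intersection complex of $\V=\V(\la)$. There is an exact sequence of MHSs
$$
H^k(D;i^!IC)\to IH^k(\Mtil_g;\V)\to H^k(\M_g;\V)\to H^{k+1}(D;i^!IC).
$$
The last term has weights at least $k+1+|\la|$ \cite{saito}, so the last
map is zero by Theorem~\ref{thm:main}. For $g\ge3$ the boundary has
codimension two \cite{kabanov}, so the first term vanishes for $k\le2$.
The case $k=0$ is trivial.
\end{proof}

We finish by showing that the slope in Theorem~\ref{thm:main} is optimal.
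In degree $2m+1$ the theorem applies from genus $3m+3$ on.

\begin{proposition}
For $m\ge1$ the group $H^{2m+1}(\M_{3m+1,2};\Q)$ has a non-zero graded
quotient of weight $2m+2$.
\end{proposition}

\begin{proof}
Let $g=3m+1$. The relation ${\mathcal R}^{m+1}_{g,(1)}$ of \cite{ppz},
restricted to $\M_g^1$, says that the coefficient of $z^{m+1}$ in
$$
\exp\Big(-\sum c_i\kappa_iz^i\Big)\,B_1(z\psi)/B_0(z\psi)
$$
vanishes. Here $B_0=1-60z+\dots=\exp\sum c_iz^i$ and $B_1=1+84z+\cdots$,
and the $\kappa_i$ are pulled back from $\M_g$. The monomial
$\kappa_1^m\psi$ has a non-zero coefficient in this relation. Subtracting
the relations for the two marked points of $\M_g^2$, we get a non-zero
polynomial $\alpha_1\psi_1+\alpha_2\psi_2$ which vanishes in
$H^{2m+2}(\M_g^2;\Q)$.

Consider the Leray spectral sequence of the $(\C^\ast)^2$-bundle
$\M_{g,2}\to\M_g^2$. The pair $(\alpha_1,\alpha_2)$ is a permanent cycle
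in $E_2^{2m,1}$ of weight $2m+2$. The boundaries are the pairs
$(\psi_2\gamma,-\psi_1\gamma)$. Up to degree $2m$ the cohomology of
$\M_g^2$ is the polynomial ring on the $\kappa_i$, $\psi_1$ and $\psi_2$
\cite{boldsen}, \cite{looijenga:stable}, \cite{mw}. As our polynomial is
non-zero, the pair is not a boundary.
\end{proof}

\begin{thebibliography}{99}

\bibitem{bbm}
M.~Bestvina, K.-U.~Bux, D.~Margalit, The dimension of the Torelli group,
{\it J. Amer. Math. Soc.} 23 (2010), 61--105.

\bibitem{boldsen}
S.~Boldsen, Improved homological stability for the mapping class group
with integral or twisted coefficients, {\it Math. Z.} 270 (2012),
297--329.

\bibitem{borel}
A.~Borel, Stable real cohomology of arithmetic groups II, {\it Manifolds
and Lie groups}, Progr. Math. 14, Birkh\"auser, 1981, 21--55.

\bibitem{cl}
S.~Canning, H.~Larson, On the Chow and cohomology rings of moduli spaces
of stable curves, arXiv:2208.02357.

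\bibitem{gaifullin}
A.~Gaifullin, Finite generation, algebraicity, and representation
stability for homology of Torelli groups, arXiv:2606.13517.

\bibitem{gkrw}
S.~Galatius, A.~Kupers, O.~Randal-Williams, $E_2$-cells and mapping class
groups, {\it Publ. Math. IH\'ES} 130 (2019), 1--61.

\bibitem{gkrw:cell}
S.~Galatius, A.~Kupers, O.~Randal-Williams, Cellular $E_k$-algebras,
arXiv:1805.07184.

\bibitem{hain}
R.~Hain, Genus 3 mapping class groups are not K\"ahler, {\it J. Topol.} 8
(2015), 213--246.

\bibitem{hm}
A.~Hatcher, D.~Margalit, Generating the Torelli group, {\it Enseign.
Math.} 58 (2012), 165--188.

\bibitem{ivanov}
N.~Ivanov, On the homology stability for Teichm\"uller modular groups:
closed surfaces and twisted coefficients, Contemp. Math. 150, AMS, 1993,
149--194.

\bibitem{kabanov}
A.~Kabanov, The second cohomology with symplectic coefficients of the
moduli space of smooth projective curves, {\it Compositio Math.} 110
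(1998), 163--186.

\bibitem{ks}
M.~Kapranov, V.~Schechtman, Shuffle algebras and perverse sheaves, {\it
Pure Appl. Math. Q.} 16 (2020), 573--657.

\bibitem{kawazumi}
N.~Kawazumi, On the stable cohomology algebra of extended mapping class
groups for surfaces, {\it Adv. Stud. Pure Math.} 52 (2008), 383--400.

\bibitem{km}
N.~Kawazumi, S.~Morita, The primary approximation to the cohomology of
the moduli space of curves and cocycles for the stable characteristic
classes, {\it Math. Res. Lett.} 3 (1996), 629--641.

\bibitem{krw}
A.~Kupers, O.~Randal-Williams, On the cohomology of Torelli groups, {\it
Forum Math. Pi} 8 (2020), e7.

\bibitem{looijenga:stable}
E.~Looijenga, Stable cohomology of the mapping class group with
symplectic coefficients and of the universal Abel--Jacobi map, {\it J.
Algebraic Geom.} 5 (1996), 135--150.

\bibitem{looijenga:sep}
E.~Looijenga, Connectivity of complexes of separating curves, {\it Groups
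Geom. Dyn.} 7 (2013), 443--450.

\bibitem{mw}
I.~Madsen, M.~Weiss, The stable moduli space of Riemann surfaces:
Mumford's conjecture, {\it Ann. of Math.} 165 (2007), 843--941.

\bibitem{mpprw}
J.~Miller, P.~Patzt, D.~Petersen, O.~Randal-Williams, Uniform twisted
homological stability, arXiv:2402.00354.

\bibitem{minahan}
D.~Minahan, The acyclicity of the complex of homologous curves,
arXiv:2305.12548.

\bibitem{ppz}
R.~Pandharipande, A.~Pixton, D.~Zvonkine, Relations on
$\overline{\mathcal M}_{g,n}$ via $3$-spin structures, {\it J. Amer.
Math. Soc.} 28 (2015), 279--309.

\bibitem{putman}
A.~Putman, The complex of homologous curves is 1-connected,
arXiv:2612.45493.

\bibitem{saito}
M.~Saito, Mixed Hodge modules, {\it Publ. RIMS} 26 (1990), 221--333.

\bibitem{ss}
S.~Sam, A.~Snowden, GL-equivariant modules over polynomial rings in
infinitely many variables, {\it Trans. Amer. Math. Soc.} 368 (2016),
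1097--1158.

\bibitem{tamarkin}
D.~Tamarkin, Formality of chain operad of little discs, {\it Lett. Math.
Phys.} 66 (2003), 65--72.

\bibitem{tshishiku}
B.~Tshishiku, Borel's stable range for the cohomology of arithmetic
groups, arXiv:1904.04902.

\bibitem{wahl}
N.~Wahl, Homological stability for mapping class groups of surfaces, {\it
Handbook of Moduli}, Vol.~III, International Press, 2013, 547--583.

\bibitem{watanabe}
T.~Watanabe, On the completion of the mapping class group of genus two,
{\it J. Algebra} 501 (2018), 303--327.

\end{thebibliography}
\end{document}
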